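\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{{\bf 1}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\num}{num}
\DeclareMathOperator{\den}{den}

\begin{document}
\title[Discrete restriction beyond the square-root barrier]{Discrete Fourier restriction to the parabola beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp discrete restriction theorem for the parabola bounds the number of quintic resonances in a finite set $A$ of integers by $|A|^{5/2}$, and no $L^p$ estimate can do better. We improve this to $|A|^{5/2-c}$, with no condition on the diameter of $A$. The weighted form of the result holds for coefficients in $\ell^q$ with some $q>2$. As an application, the Wick ordered quintic power of a periodic free Schr\"odinger wave is well defined for data in a space strictly larger than $L^2$.
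\end{abstract}

\maketitle

\section{Introduction}

Write $e(x)=e^{2\pi i x}$, and for a sequence $a=\{a_n\}$ set
\begin{equation}\label{defu}
u(x,t)=\sum_{n\in\mathbb Z}a_n e(nx+n^2t)\,.
\end{equation}
Bourgain \cite{B} asked whether $\|u\|_{L^p(\mathbb T^2)}\leq C_p\|a\|_2$ for all $p<6$. Hu and Li \cite{HL} gave a second proof of his level set estimate, and named $p=5$ among the cases left open. After the decoupling theorem \cite{BD} and the diameter-free energy bound of Cushman, Demeter and Wu \cite{CDW}, the question was settled by Deng, Fan, Guo, Guo and Luo \cite[Corollary 1.2]{DFGGL}. They proved that
\begin{equation}\label{Str}
\|u\|_p\leq C_p\|a\|_2\quad(p<6)\,,\qquad \|u\|_6\leq C(\log K)^{1/6}\|a\|_2\,,
\end{equation}
where in the second estimate $a$ is supported on at most $K$ points, $K\geq2$. The second estimate is also due to Li and Yung \cite{LY}.

These estimates are motivated by the periodic nonlinear Schr\"odinger equation, whose mass-critical case is
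\begin{equation}\label{NLS}
i\partial_tu+\partial_x^2u=\pm|u|^4u\,.
\end{equation}
Global well-posedness of the defocusing equation in $H^s$, $s>0$, was recently obtained in \cite{GWP}. Well-posedness in $L^2$ is open. The forcing of the $n$-th Fourier mode in (\ref{NLS}) is described by the Vinogradov type system
\begin{equation}\label{sys}
\begin{cases}
x_1+x_2+x_3-y_1-y_2=n\,,\\
x_1^2+x_2^2+x_3^2-y_1^2-y_2^2=n^2+\Omega\,,
\end{cases}
\end{equation}
where $\Omega=0$ corresponds to resonance. We call a solution \emph{nontrivial} if $x_i\neq y_l$ for all $i$ and $l$. For finite sets $A_1,\dots,A_5\subset\mathbb Z$, let $T$ be the number of nontrivial solutions in $A_1\times\dots\times A_5$. H\"older's inequality and the case $p=5$ of (\ref{Str}) give
\begin{equation}\label{sqrt}
T\leq C\prod_{j=1}^5|A_j|^{1/2}\,.
\end{equation}
Since $\|u\|_p\geq\|a\|_2$ for $p\geq2$, this square-root bound is the limit of the method.

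Suppose that all five sets are equal to $A$. If $A$ is an interval centered at $n$ and $\Omega=0$, then $T\gg|A|^2$. If the diameter of $A$ is polynomial in $|A|$, the divisor bound gives $T\ll|A|^{2+\e}$. For intervals, Wooley \cite{W} has passed the square-root barrier in inhomogeneous Vinogradov systems of higher degree. A function in $L^2$, however, may have its large Fourier coefficients on any set. For arbitrary $A$, incidence geometry gives the exponent $8/3$, and (\ref{sqrt}) is the best bound we know of. Our main theorem saves a power for all sets, of all relative sizes.

\begin{theorem}\label{thm1}
There are absolute constants $c,C>0$ such that, for all $n,\Omega\in\mathbb Z$ and all nonempty finite sets $A_1,\dots,A_5\subset\mathbb Z$,
$$
T\leq C(1+|\Omega|)\Big(\max_j|A_j|\Big)^{-c}\prod_{j=1}^5|A_j|^{1/2}\,.
$$
\end{theorem}

In its weighted form, this replaces the $\ell^2$ norm of restriction theory by a smaller norm.

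\begin{theorem}\label{thm2}
There is $q>2$ such that, for all $n,\Omega\in\mathbb Z$,
$$
\sum\big|f_1(x_1)f_2(x_2)f_3(x_3)f_4(y_1)f_5(y_2)\big|\leq C(1+|\Omega|)\prod_{j=1}^5\|f_j\|_{\ell^q}\,,
$$
where the sum is over the nontrivial solutions of (\ref{sys}).
\end{theorem}

The trivial solutions are removed by Wick ordering. With $\mu=\|a\|_2^2$, put
$$
{:}|u|^4u{:}\;=|u|^4u-6\mu|u|^2u+6\mu^2u\,.
$$

\begin{corollary}\label{cor1}
For some $q>2$, the map $a\mapsto{:}|u|^4u{:}$ extends from finitely supported sequences to a continuous map from $\ell^q$ to the distributions on $\mathbb T\times\mathbb R$.
\end{corollary}

\begin{corollary}\label{cor2}
Suppose that $a^{(\nu)}\to a$ in $\ell^\infty$ and $\|a^{(\nu)}\|_2^2\to\|a\|_2^2+m<\infty$. Then the corresponding waves satisfy, in the sense of distributions,
$$
|u_\nu|^4u_\nu\longrightarrow|u|^4u+6m|u|^2u+6m^2u\,.
$$
\end{corollary}

Thus a wave with uniformly small coefficients acts on a fixed mode only through its mass, however its frequencies are arranged.

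\begin{remark}
The analogue for the mass-critical cubic nonlinearity on $\mathbb T^2$ is false. Take coefficients $N^{-1/2}$ at $(j,0)$ and $(0,j)$, and $N^{-1}$ at $(j,j')$, for $1\leq j,j'\leq N$. They are bounded in $\ell^2$ and tend to zero uniformly, but the mean of $|u|^2u$ is at least $1$.
\end{remark}

\begin{remark}
We do not prove well-posedness of (\ref{NLS}) in $L^2$. The corollaries concern the nonlinearity evaluated on free waves. Our argument also gives no explicit value of $c$.
\end{remark}

The proof shows that a configuration which nearly attains (\ref{sqrt}) cannot exist. By (\ref{Str}), its variables would be almost pairwise independent. Fixing two of them leaves a conic, which carries many solutions. We sample prime powers dividing $x_i-y_l$, and find that the solutions on one conic are congruent more often than their size permits.

Several ingredients are borrowed. Comparing congruences with size is the principle of Gallagher's larger sieve \cite{G}, and of the work of Cilleruelo and C\'ordoba \cite{CC} on lattice points on circles. Lemma \ref{round} uses correlation rounding \cite{RT}. The composition of curves in Section \ref{inc} follows Elekes and R\'onyai \cite{ER}. The general plan of using entropy and heights to pass an incidence threshold is in the spirit of the recent power saving for unit distances \cite{O}. The only results we quote are (\ref{Str}) and the incidence theorems of \cite{PS} and \cite{ST}.

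Theorem \ref{thm1} is proved in Sections \ref{large}--\ref{nonres}, and the other statements in Section \ref{appl}.

\section{Large Sets of Solutions}\label{large}

Assume that Theorem \ref{thm1} is false. Then there is a sequence of examples with $K=\max_j|A_j|\to\infty$ and
$$
T\geq(1+|\Omega|)K^{-o(1)}\prod_j|A_j|^{1/2}\,.
$$
By (\ref{sqrt}), $|\Omega|\leq K^{o(1)}$. All asymptotic notation refers to this sequence, and we pass to subsequences freely. Put $k=\log K$.

Translating all variables, we may take $n=0$. Then $\Omega=2\omega$ with $\omega\in\mathbb Z$. For $\{i,j,j'\}=\{1,2,3\}$ and $\{l,l'\}=\{1,2\}$, every solution satisfies
\begin{equation}\label{ident}
\begin{split}
(x_i-y_1)(x_i-y_2)&=x_jx_{j'}+\omega\,,\\
(y_l-x_i)(y_l-x_j)&=x_{j'}(x_{j'}-y_{l'})-\omega\,.
\end{split}
\end{equation}
From now on, solution means nontrivial solution.

Fix the values of a pair $W$ of variables. If $W=(y_1,y_2)$, the other three lie on a circle. Otherwise they consist of a \emph{center} $m$ and two \emph{wings} $a,b$ of the opposite type, and
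\begin{equation}\label{conic}
b-p=m-a\,,\qquad a-p=m-b\,,\qquad (m-a)(m-b)=C_W\neq0\,,
\end{equation}
where $p$ and $C_W$ depend only on $W$. Given $W$, a wing determines the solution, and any of the three remaining variables determines it up to two choices.

For a variable $z$, let $A_z$ be its set of values. We may assume that $|A_z|=K^{h_z+o(1)}$. Put
$$
h=\tfrac12\sum_zh_z>0\,,\qquad \rho(z,z')=h-h_z-h_{z'}\,.
$$
There are $K^{h+o(1)}$ solutions. A set of solutions is \emph{large} if it has $K^{h-o(1)}$ elements. The letter $X$ denotes a uniformly random element of a large set, which we shrink as the proof proceeds. An event of probability $K^{-o(1)}$ is again a large set.

We write $H$ for entropy and $I$ for mutual information. For random variables $Y,Z$, let $p(Y|Z)$ be the conditional probability of the value that $Y$ actually takes. We abbreviate ``with probability $1-o(1)$'' to w.h.p. If $Q(\cdot|Z)\geq0$ has mass at most $B$ on the possible values of $Y$, then $\E[Q(Y|Z)/p(Y|Z)]\leq B$. So w.h.p.
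\begin{equation}\label{markov}
p(Y|Z)\geq K^{-o(1)}Q(Y|Z)/B\,.
\end{equation}
The following consequences hold w.h.p., and will be used without comment.
\begin{itemize}
\item If $Y$ has at most $N$ values given $Z$, then $p(Y|Z)\geq K^{-o(1)}/N$.
\item We have $p(Y|Z)\leq K^{o(1)}p(Y|Z,Z')$. The reverse inequality holds if $Z'$ is \emph{cheap}, meaning that it consists of independent randomness and $o(k)$ further bits.
\item If $Y$ has at most $K^{t+o(1)}$ values and $H(Y)\geq tk-o(k)$, then $p(Y)=K^{-t+o(1)}$.
\end{itemize}

\begin{lemma}\label{six}
Let $Y=(Y_1,\dots,Y_6)$ be a random solution of $Y_1^j+Y_2^j+Y_3^j=Y_4^j+Y_5^j+Y_6^j$, $j=1,2$, in which each $Y_i$ takes at most $K$ rational values. Then
$$H(Y)\leq\tfrac12\sum_iH(Y_i)+O(\log k)\,.$$
\end{lemma}

\begin{proof}
Clear denominators, and let $p_i$ be the law of $Y_i$. By H\"older's inequality and (\ref{Str}), the sum of $\prod_ip_i(Y_i)^{1/2}$ over all solutions is $O(k)$. Now apply Jensen's inequality to $\E\log\big(\prod_ip_i(Y_i)^{1/2}/p(Y)\big)$.
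\end{proof}

\begin{lemma}\label{indep}
For every pair $W=(z,z')$ we have $I(z;z')=o(k)$, and w.h.p.
$$
p(z)=K^{-h_z+o(1)}\,,\quad p(W)=K^{-h_z-h_{z'}+o(1)}\,,\quad p(X|W)=K^{-\rho(W)+o(1)}\,.
$$
In particular $\rho(W)\geq0$.
\end{lemma}

\begin{proof}
Take two copies of $X$, conditionally independent given $W$. After reordering, their two remaining triples form a solution as in Lemma \ref{six}. By nontriviality, such a triple determines $W$ up to two choices. Hence
$$
2H(X)-H(W)\leq\sum_{v\notin W}H(v)+o(k)\,.
$$
Since $2H(X)=\sum_vh_vk+o(k)$, this forces $H(W)=(h_z+h_{z'})k+o(k)$. All the claims follow.
\end{proof}

The next lemma is used to fix centers and scales.

\begin{lemma}\label{center}
{\rm(a)} Let $z,z'$ be distinct variables and $d$ a real function of two arguments. There is $c_0\in A_{z'}$ such that $d(z,c_0)\leq d(z,z')$ on a large set.

{\rm(b)} Let $t(X)$ be an integer, and let $t_z$ be a fixed function for each variable $z$. Suppose that, for each $X$, we have $t(X)=t_z(z)+O(1)$ for at least two variables $z$. Then $t$ is constant on a large set.
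\end{lemma}

\begin{proof}
(a) Fix $\e>0$. At most $K^{-\e}|A_z||A_{z'}|$ pairs $(z,z')$ admit fewer than $K^{-\e}|A_{z'}|$ such points $c_0$. By Lemma \ref{indep} these pairs have probability $o(1)$. Let $\e\to0$ slowly, and average over $c_0$.

(b) Pass to a large set on which the two variables $z,z'$ are always the same. Then $H(t)\leq I(z;z')+O(1)=o(k)$.
\end{proof}

\begin{lemma}\label{cases}
One of the following holds.

{\rm(I)} All $h_z$ are positive, and there is a variable $z_0$ such that $\rho(W)>0$ for every pair $W$ avoiding $z_0$.

{\rm(II)} Three of the variables have $h_z=h/2$.
\end{lemma}

\begin{proof}
If $W,W'$ are disjoint pairs and $z$ is the fifth variable, then $\rho(W)+\rho(W')=h_z$. Consider the graph of pairs with $\rho=0$. If it has two disjoint edges, then some $h_z=0$. In that case $\rho$ vanishes on all pairs avoiding $z$, which gives (II). A triangle also gives (II). Otherwise the graph is a star, possibly empty, and (I) holds.
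\end{proof}

\section{An Incidence Estimate}\label{inc}

In this section we exclude case (II). We use the theorem of Pach and Sharir \cite{PS} in the following form. For each $d$ there is $\delta>0$ such that $N$ points and $N$ distinct irreducible real plane curves of degree at most $d$ have $O(N^{3/2-\delta})$ incidences.

Let $W$ be the pair complementary to the three variables in (II). It has at most $K^{h/2+o(1)}$ values, and $\rho(W)=h/2$. Let $m,a$ be the center and a wing, or $x_1,x_2$ in the case of a circle. They lie on a conic
$$
Q(m-s,a-s)=r\,,\qquad Q(m,a)=a(a-m)\quad{\rm or}\quad Q(m,a)=m^2+ma+a^2\,.
$$
The real parameters $(s,r)$ depend only on $W$, and determine it up to two choices. We have $r\neq0$ w.h.p., since $r=0$ occurs only for a circle reduced to a point.

Let $X,X'$ be conditionally independent given $m$. Then $H(X,X')=3hk/2+o(k)$. Since $(W,W',m)$ determines $(X,X')$ up to four choices, $H(W,W')=hk+o(k)$. So $(s,r)\neq(s',r')$ w.h.p.

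For such $W,W'$, consider the space curve
$$
Q(m-s,a-s)=r\,,\qquad Q(m-s',a'-s')=r'\,.
$$
The discriminants of these equations in $a$ and $a'$ are distinct quadratics in $m$, with simple roots and the same leading coefficient. Neither they nor their product is a square in $\mathbb C(m)$. Thus the space curve is irreducible. So is the closure $\Gamma$ of its projection to the $(a,a')$ plane, which has degree at most four.

We claim that $\Gamma$ determines $(W,W')$ up to $O(1)$ choices. Let $\lambda\neq\lambda'$ be the roots of $Q(1,\cdot)$, with $\lambda\neq0$, and let $\kappa=\partial_aQ(1,\lambda)$. Expanding $a\sim\lambda m$ and $a'\sim\lambda'm$ at $m=\infty$, we find the branch
$$
a'=\frac{\lambda'}{\lambda}a+\Big[(1-\lambda')s'+\Big(\lambda'-\frac{\lambda'}{\lambda}\Big)s\Big]-\frac{\lambda r'+\lambda'r}{\kappa a}+O(a^{-2})
$$
of $\Gamma$. For the hyperbola, $(\lambda,\lambda')=(1,0)$. This branch then gives $(s',r')$, and the symmetric branch gives $(s,r)$. For the circle, $\lambda=\overline{\lambda'}=e(1/3)$, and the two complex coefficients give the four real numbers $s,s',r,r'$. The claim follows, because $\Gamma$ has $O(1)$ branches at infinity.

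The pairs $(X,X')$ therefore give $K^{3h/2-o(1)}$ distinct incidences between the $K^{h+o(1)}$ points of $A_a\times A_a$ and at most $K^{h+o(1)}$ curves. This contradicts the theorem of Pach and Sharir.

From now on we are in case (I). As every $h_z$ is positive, we may remove $0$ from all five sets.

\section{Sampling Prime Powers}\label{sample}

Let $D=D(X)$ be a nonzero integer with $\log|D|\leq L$, and let $\Lambda$ be the von Mangoldt function. A \emph{sample} from $D$ is a random integer $q$ chosen as follows. Given $X$, it equals each prime power dividing $D$ with probability $\Lambda(q)/L$, and it equals $1$ with the remaining probability. Put
$$
\theta(q)=\Lambda(q)/L\quad(q>1)\,,\qquad\theta(1)=\max_X\big(1-\log|D|/L\big)\,.
$$
Let $S=(q_1,\dots,q_r)$ consist of samples that are conditionally independent given $X$, and let $\theta(S)=\prod_t\theta(q_t)$. Then $p(S|X)\leq\theta(S)$. For every integer $N\neq0$,
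\begin{equation}\label{mass}
\sum_{S:\ {\rm all}\ q_t\ {\rm divide}\ N}\theta(S)=\Big(\theta(1)+\frac{\log|N|}{L}\Big)^r\,.
\end{equation}

\begin{lemma}\label{recover}
Let $Y$ be a function of $X$. Suppose that $D$ divides a nonzero integer $N(Y)$ with $\log|N(Y)|=O(L)$. Then $I(S;Y)\geq I(S;X)-O(r)$.
\end{lemma}

\begin{proof}
We have
$$
I(S;X)\leq\E\log\frac{\theta(S)}{p(S)}=I(S;Y)+\E\log\frac{\theta(S)}{p(S|Y)}\,.
$$
The last term is $O(r)$ by Jensen's inequality and (\ref{mass}).
\end{proof}

If the samples carry little information, then $D$ almost divides a fixed modulus of comparable logarithmic size.

\begin{lemma}\label{pool}
Let $Z=(Z_1,\dots,Z_r)$ have conditionally independent, identically distributed entries given $X$, each of which includes a sample from $D$. Suppose that $I(Z;X)=O(r)$. Then for every $\eta>0$ there is a positive integer $M=M(Z)$ such that
$$
\log M\leq C(\eta)L\,,\qquad\E\log\frac{|D|}{\gcd(D,M)}\leq\eta L\,.
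$$
The integer for $\eta$ divides the integer for any smaller $\eta$.
\end{lemma}

\begin{proof}
The numbers $I(Z_{t+1};X|Z_1,\dots,Z_t)$ do not increase with $t$. So one further sample $q$ satisfies $I(q;X|Z)=O(1)$. Let $\pi_q$ be the probability, given $Z$, that $q$ divides $D$. The value $q=1$ contributes a nonnegative amount to the mutual information, and hence
$$
\E\sum_q\Lambda(q)\pi_q\log(1/\pi_q)=O(L)\,.
$$
Since $\pi_{\ell^j}$ does not increase with $j$, the prime powers with $\pi_q\geq\delta$ are exactly those dividing some integer $M$. We have $\log M\leq L/\delta$. The expectation in the lemma equals $\E\sum_{\pi_q<\delta}\Lambda(q)\pi_q=O(L/\log(1/\delta))$.
\end{proof}

Now consider finitely many equivalence relations $\sim_i$ on $\mathbb Q$, with weights $\lambda_i\geq0$ of total size $O(L)$. Set
$$
F(a,b)=\sum_i\lambda_i\Id_{\{a\sim_ib\}}\,,\qquad
\langle\nu,\nu'\rangle=\iint F\,d\nu\,d\nu'=\sum_i\lambda_i\sum_B\nu(B)\nu'(B)\,,
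$$
where $B$ runs over the classes of $\sim_i$. This form is positive semidefinite, and $\|\cdot\|$ denotes its seminorm.

\begin{lemma}\label{round}
Let $u,v,W,W'$ be functions of $X$, with $u,v$ rational. Let $Z_0$ be a random variable, on which $F$ may depend. Fix $\delta,\sigma>0$, and assume the following for some number $G$.
\begin{itemize}
\item $I(u;v|Z_0)=o(k)$ and $\E F(u,v)\geq G-\delta L$.
\item $F(a,a')\leq G+\delta L$ if $a\neq a'$ are both values of $u$, or both values of $v$.
\item $p(u|Z_0,W)\leq K^{-\sigma}$ and $p(v|Z_0,W')\leq K^{-\sigma}$ w.h.p.
\end{itemize}
Then $\E F(u,v)\leq G+\delta L+o(L)$. Moreover, there is $Z=(Z_0,Z')$, with $Z'$ cheap, such that
$$
\E\|\nu_u^W-\nu_u\|^2+\E\|\nu_v^{W'}-\nu_v\|^2+\E\|\nu_u-\nu_v\|^2\leq4\delta L+o(L)\,.
$$
Here $\nu_u$ and $\nu_u^W$ are the laws of $u$ given $Z$ and given $(Z,W)$, and similarly for $v$.
\end{lemma}

\begin{proof}
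Choose $i$ with probability proportional to $\lambda_i$, and give independent random signs to the classes of $\sim_i$. This defines a random function $\xi:\mathbb Q\to\{\pm1\}$ for which $\E_\xi\,\xi(a)\xi(b)=F(a,b)/\sum_i\lambda_i$.

Take $r=o(k)$ with $I(u;v|Z_0)=o(r)$. Take independent copies $\xi_1,\dots,\xi_r$, and put $U_t=\xi_t(u)$ and $V_t=\xi_t(v)$. By the chain rule,
$$
\sum_{t\leq r}I\big(U_t;V_t\,\big|\,Z_0,\xi_{\leq t},U_{<t},V_{<t}\big)\leq I(u;v|Z_0)\,.
$$
So some term is $o(1)$. For that $t$, put $Z'=(\xi_{<t},U_{<t},V_{<t})$. By Pinsker's inequality, the covariance of $U_t$ and $V_t$ given $(Z,\xi_t)$ is $o(1)$ in mean absolute value. Averaging over $\xi_t$, we obtain
$$
\E\langle\nu_u,\nu_v\rangle=\E F(u,v)+o(L)\,.
$$
Two independent draws from $\nu_u^W$ are distinct w.h.p. Hence $\E\|\nu_u^W\|^2\leq G+\delta L+o(L)$, and likewise for $v$. The sum in the lemma equals
$$
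\E\|\nu_u^W\|^2+\E\|\nu_v^{W'}\|^2-2\E\langle\nu_u,\nu_v\rangle\,,
$$
and is nonnegative. Both conclusions follow.
\end{proof}

\section{The Resonant Case}\label{res}

In this section we exclude $\omega=0$. After relabeling, $z_0$ is $x_1$ or $y_2$. Thus $\rho(x_2,x_3)$ and $\rho(x_3,y_1)$ are positive.

For a nonzero rational $z$ in lowest terms, let $\num z$ and $\den z$ be the absolute values of its numerator and denominator. Its height is $\hg{}t$-notation $\hgt(z)=\log\max(\num z,\den z)$. Let $\hgt(X)$ be the logarithm of the largest absolute value of a coordinate of $X$, after the greatest common divisor has been removed.

\subsection*{Step 1: normalization}
By Lemma \ref{indep}, $\hgt(X)\geq\hgt(x_1/y_2)\gg k$ w.h.p. Lemma \ref{center}(a) gives $c_0$ with $\hgt(x_1/c_0)\leq\hgt(x_1/y_2)$ on a large set. On this set $\max_z\hgt(z/c_0)\asymp\hgt(X)$. By the linear equation, at least two variables have $\hgt(z/c_0)\asymp\hgt(X)$. So Lemma \ref{center}(b) fixes the dyadic size of $\hgt(X)$.

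The system is homogeneous, so we may divide all variables by $c_0$. They are now rational. For some $L\gg k$, they and their differences have height at most $L$, while
\begin{equation}\label{height}
\hgt(X)\gg L\,.
\end{equation}

\subsection*{Step 2: a fixed modulus}
Fix $\eta_1>\eta_2>0$. We claim that there are integers $M_1,M_2$, with $M_1$ dividing $M_2$,
$$
\log M_1\leq C(\eta_1)L\,,\qquad\log M_2\leq C(\eta_1,\eta_2)L\,,
$$
such that the following holds on a large set.

\smallskip
$(*)$ \emph{For $s=1,2$, the denominator of each variable, and the numerator and denominator of each $x_i-y_l$, divide $M_s$ times a positive integer not exceeding $e^{\eta_sL}$.}
\smallskip

We first show, for two kinds of integers $D$, that
\begin{equation}\label{Jsmall}
J:=I(S;X)\leq\mathcal E\,,\qquad{\rm where}\quad\mathcal E=O(r)+o(k)\,.
\end{equation}

The first kind is $D=\gcd(\den z,\den z')$ for two distinct variables. Here Lemmas \ref{recover} and \ref{indep} give
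$$
2J-\mathcal E\leq I(S;z)+I(S;z')\leq I(S;z,z')+I(z;z')\leq J+o(k)\,.
$$

The second kind is, up to a permutation of the indices,
$$
D=\gcd\big(\num x_3,\ \num(x_1-y_1),\ \num(x_2-y_2)\big)\,.
$$
Put $W=(x_2,y_2)$ and $\Sigma=(h_{x_1}+h_{x_3}+h_{y_1})k$. Let $X,X'$ be conditionally independent given $(W,S)$, and set
$$
U=(x_3,x_3',x_1)\,,\qquad V=(y_1,x_1',y_1')\,.
$$
By Lemma \ref{recover}, $H(W|S)\leq H(W)-J+\mathcal E$. Therefore
\begin{equation}\label{lower}
H(U,V|S)=2H(X|S)-H(W|S)\geq\Sigma-J-\mathcal E\,.
\end{equation}
For $j=1,2$ we have $x_3^j-(x_3')^j+x_1^j=y_1^j+(x_1')^j-(y_1')^j$. Let $\zeta$ be this pair of common values. Let $\widetilde U$ consist of two copies of $U$ that are conditionally independent given $(\zeta,S)$, and define $\widetilde V$ likewise. Then
$$
H(U,V|S)\leq H(U|S)+H(V|S)-H(\zeta|S)=\tfrac12H(\widetilde U|S)+\tfrac12H(\widetilde V|S)\,.
$$
After reordering, Lemma \ref{six} applies to both $\widetilde U$ and $\widetilde V$. We apply it to $\widetilde U$ conditionally on $S$, and use Lemma \ref{recover} for $x_3$. This gives
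$$
H(\widetilde U|S)\leq2H(x_3|S)+H(x_1|S)+o(k)\leq(2h_{x_3}+h_{x_1})k-2J+\mathcal E\,.
$$
We apply it to $\widetilde V$ without conditioning, and use Lemma \ref{recover} for $(x_1',y_1')$. This gives
$$
H(\widetilde V|S)\leq H(\widetilde V)-I(S;x_1',y_1')\leq(2h_{y_1}+h_{x_1})k-J+\mathcal E\,.
$$
So $H(U,V|S)\leq\Sigma-\frac32J+\mathcal E$. Comparison with (\ref{lower}) proves (\ref{Jsmall}).

Choose $r=o(k)$ larger than the $o(k)$ term in (\ref{Jsmall}), and apply Lemma \ref{pool} with $Z=S$. Since $J=o(k)$, w.h.p. the value of $S$ leaves $X$ with conditional entropy $hk-o(k)$. For such a value, an event of conditional probability at least $1/2$ is a large set. By Markov's inequality we obtain a large set on which $D$ has the property in $(*)$. Do this successively for all $D$ of both kinds, with each $\eta_s$ divided by a large constant.

It remains to bound the integers in $(*)$ by products of these $D$. Let $D_0$ be the least common denominator of the variables. By the linear equation, $D_0$ divides the product of the integers of the first kind. Fix a prime, with valuation $v$, and put $t=v(x_1-y_1)-v(D_0)$. Suppose that $t>0$. By (\ref{ident}), $v(x_2)+v(x_3)\geq t$, so that, say, $v(x_3)\geq t/2$. Then $v(x_2-y_2)\geq t/2$ by the linear equation. Hence $\num(x_1-y_1)$ divides $D_0$ times the square of the product of the integers of the second kind. This proves $(*)$.

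\subsection*{Step 3: congruences on a conic}
Let $W$ be $(x_2,x_3)$ or $(x_3,y_1)$, with $m,a,b,p$ as in (\ref{conic}). We claim that, if $\eta_2$ is small in terms of $\eta_1$, then on a large set
\begin{equation}\label{ratio}
\hgt\Big(\frac{m-a}{m-b}\Big)=O(\eta_1L)\,.
\end{equation}

On a large set, $\log|m-b|$ is within $\eta_2L$ of a fixed number $t$. By Lemma \ref{center}(a), we may also assume that all values of $m$ and $b$ lie in one interval of length $4e^{t+\eta_2L}$. For $s=1,2$, let
$$
\mathcal L_s=\{(\ell,j):\ \ell\ {\rm prime},\ j\in\mathbb Z,\ -v_\ell(M_s)<j\leq v_\ell(M_s)\}\,,
$$
and define
$$
F(z,z')=\sum_{(\ell,j)\in\mathcal L_2}\Id_{\{v_\ell(z-z')\geq j\}}\log\ell\,.
$$
For distinct values $z,z'$ of the variables, $(*)$ gives
$$
F(z,z')\leq\log\num\big(M_2(z-z')\big)\leq\log|z-z'|+\log M_2+2\eta_2L\,.
$$
It also gives $F(m,b)\geq\log|m-b|+\log M_2-\eta_2L$. So Lemma \ref{round} applies with $u=m$, $v=b$, $W'=W$, $G=t+\log M_2$ and $Z_0$ trivial. It yields
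\begin{equation}\label{same}
\E\|\nu_b^W-\nu_m^W\|^2=O(\eta_2L)\,.
\end{equation}

Fix a prime $\ell$, and put $\alpha=v_\ell(m-a)=v_\ell(b-p)$ and $\beta=v_\ell(m-b)=v_\ell(a-p)$. The sum $\gamma=\alpha+\beta$ depends only on $W$. Let $B=p+\ell^j\mathbb Z_\ell$, where $j\leq\lceil\gamma/2\rceil$. At least one of $a,b$ lies in $B$. Since $m-p=(a-p)+(b-p)$, the center lies in $B$ exactly when both wings do. Thus
$$
\nu_b^W(B)-\nu_m^W(B)=\mathbb P(\beta<j\,|\,Z,W)\,.
$$
By (\ref{same}) and the Cauchy--Schwarz inequality,
$$
\E\sum_{(\ell,j)\in\mathcal L_1}\Id_{\{\beta<j\leq\lceil\gamma/2\rceil\}}\log\ell=O\big((C(\eta_1)\eta_2)^{1/2}L\big)=O(\eta_1L)\,.
$$
If $\beta<j\leq\lceil\gamma/2\rceil$, then $\beta<j\leq\alpha$. So by $(*)$ the pairs $(\ell,j)\notin\mathcal L_1$ would add at most $2\eta_1L$ to this sum. For each $\ell$ there are at least $(\alpha-\beta)/2$ such $j$. Consequently
$$
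\E\log\num\Big(\frac{m-a}{m-b}\Big)=O(\eta_1L)\,.
$$
Apply Markov's inequality, and repeat the argument with $a$ and $b$ interchanged. This proves (\ref{ratio}).

\subsection*{Step 4: conclusion}
Put $d=x_1-y_2$. Applying (\ref{ratio}) to the two conics, we find that $(x_1-y_1)/d$ and $(x_2-y_2)/d$ have height $O(\eta_1L)$ on a large set. Now
$$
x_3=-(x_1-y_1)-(x_2-y_2)\,,\qquad x_2=(x_1-y_1)d/x_3\,.
$$
So every variable, divided by $d$, has height $O(\eta_1L)$. For small $\eta_1$ this contradicts (\ref{height}).

\section{The Non-resonant Case}\label{nonres}

Now let $0<|\omega|\leq K^{o(1)}$. Here the variables remain integers.

\subsection*{Step 1: normalization}
Among the differences $x_i-y_l$ that involve $z_0$, take the largest in absolute value. After passing to a large set and relabeling, it is $D=x_1-y_2$. By Lemma \ref{indep} we may assume that $\log|D|\gg k$. In particular $|\omega|\leq|D|$.

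Suppose that $z_0=y_2$. Then $x_i=y_2+O(D)$ for all $i$, and $y_1=2y_2+O(D)$. The second identity in (\ref{ident}) shows that every variable is $O(D)$. In this case put $c_z=0$ for all $z$.

Suppose that $z_0=x_1$. Then $y_l=x_1+O(D)$ for both $l$. Also $x_2x_3=O(D^2)$ and $x_2+x_3=x_1+O(D)$. So we may assume that $x_3=O(D)$ and $x_2=x_1+O(D)$. By Lemma \ref{center}(a), $|x_1-c_0|\leq|D|$ on a large set. In this case put $c_{x_3}=0$, and $c_z=c_0$ for the other variables.

In both cases $\max_z|z-c_z|\asymp|D|$, and the numbers $z-c_z$ satisfy the linear equation. So two of them have size $\asymp|D|$. By Lemma \ref{center}(b), we may assume that $R\leq|D|<2R$ for a fixed $R$, and that each $A_z$ lies in an interval of length $O(R)$.

Put $L=\log2R\gg k$, and write $f=x_2$, $g=x_3$, $w=y_1$. Then $w=f+g+D$, and
\begin{equation}\label{two}
fg+\omega=D(x_1-w)\,,\qquad g(g-w)-\omega=D(f-y_2)\,.
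\end{equation}
Both of these integers are nonzero and $O(R^2)$. The three pairs formed from $f,g,w$ avoid $z_0$. Let $3\sigma>0$ be the least of their values of $\rho$.

\subsection*{Step 2: the larger sieve}
Take $r\asymp k$ samples from $D$, with $3^r\leq K^\sigma$. Note that $\theta(1)=O(1/L)$. Let $Z_0$ consist of $S$ together with the residues of $f$ and $g$ modulo each $q_t$. Put $\Theta=\theta(S)/p(Z_0)$.

Let $W$ be $(f,g)$ or $(g,w)$. Given $W$, the samples determine $Z_0$. By (\ref{two}) and (\ref{mass}), their total $\theta$-mass is at most $3^r$. So Bayes' rule and (\ref{markov}) show that w.h.p.
\begin{equation}\label{rich}
p(X|Z_0,W)\leq p(X|W)\frac{\theta(S)}{p(Z_0|W)}\leq K^{-\rho(W)+\sigma+o(1)}\,.
\end{equation}

Modulo the least common multiple of the samples, we have $fg\equiv-\omega$. So the residue of either of $f,g$ determines that of the other up to $|\omega|$ choices. Let $z$ be $f$ or $g$. By (\ref{mass}), the values of $Z_0$ that are compatible with two given distinct elements of $A_z$ have total $\theta$-mass at most
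\begin{equation}\label{sieve}
|\omega|\,(1+O(1/L))^r=K^{o(1)}\,.
\end{equation}
Let $N_z$ be the number of elements of $A_z$ compatible with $Z_0$. By (\ref{sieve}), $\E[\Theta N_z(N_z-1)]\leq K^{2h_z+o(1)}$. Hence w.h.p.
\begin{equation}\label{Nz}
N_z\leq\max\big\{1,\ K^{h_z+o(1)}\Theta^{-1/2}\big\}\,.
\end{equation}
By (\ref{rich}), $N_f\geq K^{\rho(g,w)-\sigma-o(1)}>1$ w.h.p. Since $h_f-\rho(g,w)=h_g-\rho(f,w)$, it follows that
$$
\Theta^{1/2}\leq K^{\min(h_f,h_g)-2\sigma+o(1)}\,.
$$
So the maximum in (\ref{Nz}) is attained by its second entry, for both $f$ and $g$. Thus $p(z|Z_0)\geq K^{-h_z-o(1)}\Theta^{1/2}$ w.h.p. On the other hand, w.h.p.
$$
K^{-o(1)}p(f|Z_0)p(g|Z_0)\leq p(f,g|Z_0)\leq p(f,g)\Theta=K^{-h_f-h_g+o(1)}\Theta\,.
$$
All of these inequalities are therefore equalities up to $K^{o(1)}$. We conclude that $I(f;g|Z_0)=o(k)$, and that w.h.p.
\begin{equation}\label{tight}
p(z|Z_0)=K^{-h_z+o(1)}\Theta^{1/2}\leq K^{-\sigma}\qquad(z=f,g)\,.
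\end{equation}

\subsection*{Step 3: short progressions}
Fix $\eta_1>0$, and then $\eta_2>0$ small in terms of $\eta_1$. Since $I(Z_0;X)\leq H(X)=O(r)$, Lemma \ref{pool} gives corresponding integers $M_1(Z_0)$ and $M_2(Z_0)$. For fractions in lowest terms and a prime power $q$, write $a/b\sim_qa'/b'$ if $q$ divides $ab'-a'b$. This is equality in $\mathbb P^1(\mathbb Z/q\mathbb Z)$. Let $F$ be formed from the relations $\sim_q$ with $q$ dividing $M_2$, with weights $\Lambda(q)$. Put $g^*=-\omega/g$.

For distinct values, $F(f,f')$ and $F(g^*,g'^*)$ are at most $L+o(L)$. By (\ref{two}),
$$
F(f,g^*)\geq\log\gcd(D,M_2)-\log|\omega|\,.
$$
So Lemma \ref{round} applies with $u=f$, $v=g^*$, $G=L$, $W=(g,w)$ and $W'$ trivial. It gives $Z=(Z_0,Z')$ with
\begin{equation}\label{hodge}
\E\|\nu_f^W-\nu_f\|^2=O(\eta_2L)\,,\qquad\E F(f,g^*)\leq L+O(\eta_2L)\,.
\end{equation}

Let $\chi_q$, $\widetilde\chi_q$ and $\psi_q$ be the indicators of the events that $q$ divides $D$, that $f\sim_qg^*$, and that $q$ divides $g(g-w)-\omega$. Let $t_q$ be the $\nu_f$-measure of the $\sim_q$ class of $g^*$. It is a function of $(Z,g)$. Write $[\varphi]=\E\sum\Lambda(q)\varphi_q$, where the sum is over the $q$ dividing $M_1$.

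We have $\chi_q\leq\widetilde\chi_q$, except for prime powers of total weight at most $\log|\omega|$. So the second part of (\ref{hodge}) gives $[\,|\chi-\widetilde\chi|\,]=O(\eta_2L)$. Also, $\E(\widetilde\chi_q|Z,W)$ is the $\nu_f^W$-measure of the class of $g^*$. By the first part of (\ref{hodge}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{test}
[\chi\varphi]=[t\varphi]+O(\eta_1L)\qquad{\rm whenever}\quad\varphi_q=\varphi_q(Z,W)\in[0,1]\,.
\end{equation}

First take $\varphi=\psi$, and let $\overline\psi_q=\E(\psi_q|Z,g)$. Since $\chi_q\leq\psi_q$ by (\ref{two}),
$$
[t\overline\psi]=[t\psi]\geq[\chi]-O(\eta_1L)\geq L-O(\eta_1L)\,.
$$
Let $w,w'$ be conditionally independent given $(Z,g)$. By (\ref{rich}) they are distinct w.h.p. A common divisor of $g(g-w)-\omega$ and $g(g-w')-\omega$ divides $\omega(w-w')$. Hence $[\overline\psi{}^2]\leq L+o(L)$. The Cauchy--Schwarz inequality now gives $[t^2]\geq L-O(\eta_1L)$.

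Next take $\varphi=t$ in (\ref{test}). We get $[\chi t]\geq L-O(\eta_1L)$. Let $f'$ be drawn from $\nu_f$, independently of $X$ given $Z$. If $q$ divides $D$ and $f'\sim_qg^*$, then $q$ divides both $fg+\omega$ and $f'g+\omega$, and so it divides $\omega(f-f')$. Therefore
$$
\E\log\gcd(D,f-f')\geq L-O(\eta_1L)\,.
$$

We now let $\eta_1\to0$ slowly enough that $Z'$ remains cheap. Call a rational number \emph{small} if its height is $o(L)$, uniformly in the elements under consideration. Zero counts as small, and a fixed rational function of small numbers is small. Since $D$ and $f-f'$ are $O(R)$, we have shown that
\begin{equation}\label{small}
(f-f')/D\quad\text{is nonzero and small w.h.p.}
\end{equation}

The pair $(f,f')$ is also nearly uniform. Indeed, by (\ref{markov}) and (\ref{sieve}), $p(Z_0|f,f')\geq K^{-o(1)}\theta(S)$ w.h.p. Moreover
$$
p(f'|Z_0,f)\leq K^{o(1)}p(f'|Z)\leq K^{o(1)}p(f'|Z_0)\,.
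$$
So (\ref{tight}) gives the upper bound in
\begin{equation}\label{uniform}
p(f,f')=\frac{p(Z_0)\,p(f|Z_0)\,p(f'|Z_0,f)}{p(Z_0|f,f')}=K^{-2h_f+o(1)}\qquad{\rm w.h.p.}
\end{equation}
The lower bound holds because the pair has at most $K^{2h_f+o(1)}$ values.

\subsection*{Step 4: a single progression}
We show that these short progressions behave like lines in a real vector space.

\begin{lemma}\label{lines}
Let $B$ be a set of $N\leq K$ integers, and fix $\sigma'>0$. Let $\mathcal T$ be a nonempty family of three-element subsets of $B$, such that $(b''-b)/(b'-b)$ is small whenever $\{b,b',b''\}\in\mathcal T$. Call a pair an edge if it lies in a member of $\mathcal T$. Suppose that each point of $B$ lies in at least $NK^{-o(1)}$ edges, and that each edge lies in at least $K^{\sigma'}$ triples. Then there are $b_0,b_1\in B$ such that at least $N^2K^{-o(1)}$ edges consist of points $b$ with $(b-b_0)/(b_1-b_0)$ small.
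\end{lemma}

\begin{proof}
For a tuple $\tau$ of points of $B$, let $V(\tau,s)$ be the set of points of $B$ that are affine combinations of $\tau$ with rational coefficients of height at most $s$. Below, $\tau$ has bounded length, $s=o(L)$ exceeds the heights in the hypothesis, and $s'$ is a large constant multiple of $s$.

Put $U=V(\tau,s)$. At least $|U|NK^{-o(1)}$ edges start in $U$. Suppose that half of them end outside $V(\tau,s')$. Then some $b^*\notin V(\tau,s')$ is joined to $|U|K^{-o(1)}$ points of $U$. Different edges of this kind have disjoint sets of third points, since otherwise $b^*$ would be an affine combination of two points of $U$, and would lie in $V(\tau,s')$. So adjoining $b^*$ to $\tau$, and multiplying $s$ by a constant, multiplies $|U|$ by at least $K^{\sigma'-o(1)}$.

Starting from a single point, this can happen only boundedly many times. When it fails, half of the edges end in $V(\tau,s')$, which therefore has $NK^{-o(1)}$ points. Repeat the argument with this set as $U$. Further growth is impossible. So we obtain $N^2K^{-o(1)}$ edges which lie, together with all their third points, in one set $V(\tau,s)$ with $s=o(L)$.

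Passing to a subsequence and discarding points of $\tau$, we may assume that $\tau$ satisfies no nontrivial affine relation with small coefficients. The coefficients then embed $V(\tau,s)$ in some $\mathbb Q^d$, and the triples of $\mathcal T$ in it become collinear. Project generically to the plane.

By the Szemer\'edi--Trotter theorem \cite{ST}, there are $O(N^2/j^3+N/j)$ lines with at least $j\geq2$ points. Hence the lines with between $K^{\sigma'}$ and $NK^{-\e}$ points contain $O(N^2K^{-\sigma'}+N^2K^{-\e})$ pairs. Let $\e\to0$ slowly. Then most of our edges lie on lines with at least $NK^{-\e}$ points. There are $K^{o(1)}$ such lines, and one of them has the required property.
\end{proof}

Let $f,f',f''$ be independent draws from $\nu_f$ given $Z$. By (\ref{tight}), (\ref{small}) and (\ref{uniform}), the following hold w.h.p., for every ordering of the three.
\begin{itemize}
\item They are distinct, and $(f''-f)/(f'-f)$ is small.
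\item $p(f)=K^{-h_f+o(1)}$, $p(f,f')=K^{-2h_f+o(1)}$ and $p(f''|f,f')\leq K^{-\sigma/2}$.
\item Given the values of $f$ and $f'$, the event in (\ref{small}) has probability at least $1/2$.
\end{itemize}
Start with the triples that have these properties. Repeatedly delete any point or pair whose surviving triples carry less than $1/100$ of its original probability, together with those triples. The total probability deleted is less than $1/2$. What remains satisfies the hypotheses of Lemma \ref{lines}, with $N=K^{h_f+o(1)}$ and $\sigma'=\sigma/3$.

Put $d=b_1-b_0$. The edges given by the lemma have total probability $K^{-o(1)}$. So there is a large set of solutions on which
\begin{equation}\label{oneline}
(f-b_0)/d\quad{\rm and}\quad D/d\quad\text{are small.}
\end{equation}

\subsection*{Step 5: conclusion}
By Lemma \ref{indep}, w.h.p. the value of $x_1$ occurs in this large set together with $K^{-o(1)}|A_{y_2}|$ values of $y_2$. By averaging, there is $c_1\in A_{y_2}$ such that $(x_1-c_1)/d$ is small on a large subset.

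Since $\rho(f,g)>0$, almost every $X$ in this subset has a companion $X'\neq X$ in it with the same $(f,g)$. Then $D\neq D'$. Put $E=x_1-w$. By (\ref{two}), $DE=D'E'$, and so
$$
E\,(1-D/D')=E-E'=(x_1-x_1')-(D-D')\,.
$$
Thus $E/d$ is small, and $(fg+\omega)/d^2$ is small on a large set.

By Lemma \ref{indep}, that set contains two solutions with the same $g$ and different values $f,f'$. Subtracting, we see that $g(f-f')/d^2$ is small. By (\ref{oneline}), $g/D$ is small, so that $\gcd(g,D)=e^{L-o(L)}$. But $\gcd(g,D)$ divides $\omega$ by (\ref{two}), and $0<|\omega|\leq e^{o(L)}$. This contradiction completes the proof of Theorem \ref{thm1}.

\section{Weighted Estimates and the Quintic Nonlinearity}\label{appl}

We first prove Theorem \ref{thm2}. We may assume that $c\leq1/2$. Theorem \ref{thm1} gives
\begin{equation}\label{restricted}
T\leq C(1+|\Omega|)\prod_j|A_j|^{\frac12-\frac c5}\,.
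\end{equation}
Arrange the values of $|f_j|$ in decreasing order, and split them into blocks of $1,2,4,\dots$ terms. On the block with $2^i$ terms we have $|f_j|\leq2^{-i/q}\|f_j\|_q$. Apply (\ref{restricted}) to each choice of five blocks. The resulting series converges when $\frac12-\frac c5<\frac1q<\frac12$. This proves Theorem \ref{thm2}.

We turn to Corollary \ref{cor1}. Expand ${:}|u|^4u{:}$ as a sum over $(x_1,x_2,x_3,y_1,y_2)$. The coefficient of $a_{x_1}a_{x_2}a_{x_3}\overline{a_{y_1}a_{y_2}}$ is
$$
\sum_{\mathcal M}(-1)^{|\mathcal M|}\prod_{(i,l)\in\mathcal M}\Id_{\{x_i=y_l\}}\,,
$$
where $\mathcal M$ runs over the partial matchings between $\{1,2,3\}$ and $\{1,2\}$. This coefficient is bounded. It vanishes if some $x_i=y_l$ and no third variable has the same value.

So in a trivial solution with nonzero coefficient, three variables share a value. That value determines the solution of (\ref{sys}) up to two choices. The number of these solutions is therefore bounded by a constant times the smallest of three of the $|A_j|$, for each choice of the three variables. This is at most $C(\max_j|A_j|)^{-1/2}\prod_j|A_j|^{1/2}$, so these solutions also satisfy (\ref{restricted}).

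Summing over $\Omega$, we obtain for $\varphi\in C_c^\infty(\mathbb R)$
$$
\Big|\iint{:}|u|^4u{:}\ \varphi(t)\,e(-nx-n^2t)\,dx\,dt\Big|\leq C\sum_{\Omega\in\mathbb Z}(1+|\Omega|)|\widehat\varphi(\Omega)|\ \|a\|_q^5\,,
$$
uniformly in $n$. The same bound holds for the associated five-linear form. Expanding a test function in its Fourier series in $x$, we get Corollary \ref{cor1}.

Finally we prove Corollary \ref{cor2}. The same argument applies to ${:}|u|^2u{:}\;=|u|^2u-2\mu u$, because in the cubic system any one variable determines a nontrivial solution up to two choices. By (\ref{Str}), for $a\in\ell^2$ both Wick products agree with the expressions that define them. We also have
$$
|u|^4u={:}|u|^4u{:}+6\mu\,{:}|u|^2u{:}+6\mu^2u\,.
$$
The hypotheses imply that $a^{(\nu)}\to a$ in $\ell^q$. Hence $|u_\nu|^4u_\nu$ converges to
$$
{:}|u|^4u{:}+6(\mu+m)\,{:}|u|^2u{:}+6(\mu+m)^2u=|u|^4u+6m|u|^2u+6m^2u\,,
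$$
as claimed.

\begin{thebibliography}{99}

\bibitem{B} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{CC} J. Cilleruelo and A. C\'ordoba, \emph{Trigonometric polynomials and lattice points}, Proc. Amer. Math. Soc. 115 (1992), 899--905.

\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{ER} G. Elekes and L. R\'onyai, \emph{A combinatorial problem on polynomials and rational functions}, J. Combin. Theory Ser. A 89 (2000), 1--20.

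\bibitem{G} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971), 77--81.

\bibitem{HL} Y. Hu and X. Li, \emph{Discrete Fourier restriction associated with Schr\"odinger equations}, Rev. Mat. Iberoam. 30 (2014), 1281--1300.

\bibitem{LY} Z. K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola}, arXiv:2609.33949.

\bibitem{O} OpenAI, \emph{A power saving for planar unit distances}, preprint, 2026.

\bibitem{PS} J. Pach and M. Sharir, \emph{On the number of incidences between points and curves}, Combin. Probab. Comput. 7 (1998), 121--127.

\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA (2012), 373--387.

\bibitem{ST} E. Szemer\'edi and W. T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica 3 (1983), 381--392.

\bibitem{W} T. D. Wooley, \emph{Subconvexity in inhomogeneous Vinogradov systems}, Q. J. Math. 74 (2023), 389--418.

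\bibitem{GWP} \emph{Sharp Strichartz estimates and global well-posedness for the periodic quintic nonlinear Schr\"odinger equation}, arXiv:2612.46708.

\end{thebibliography}

\end{document}
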